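# Poisson statistics at the Lifshitz edge and one-island localization for Brownian motion among Poissonian obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Schrödinger operator with Poissonian obstacles in dimension $d\ge2$. The obstacles may be hard balls, soft compactly supported potentials, or potentials with a tail $|x|^{-\alpha}$, where $\alpha>d$ and $\alpha\ne d+2$. We prove a ratio limit theorem for the Lifshitz tail and deduce that the lowest eigenvalues in a large box converge to a Poisson process. This gives the limit laws of the ground state energy and of the spectral gap, and confirms the size of the gap predicted by Sznitman for the Kac–Luttinger model. For soft and polynomial potentials we then prove that quenched Brownian motion localizes in a single island. We find the limit laws of the island's position and of the survival probability, and we prove aging.

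## 1. Introduction

### 1.1 Setting

Let $d\ge2$, and let $\omega=\{\omega_i\}$ be a Poisson process of unit intensity on $\mathbb R^d$, with law $\mathbb P$. We study $H=-\frac12\Delta+V$ in three models.

* **(H)** $V=0$, with Dirichlet conditions on the closed balls of radius $a$ around the $\omega_i$. This is the Kac–Luttinger model.
* **(S)** $V=\sum_iW(\cdot-\omega_i)$, where $W\ge0$ is bounded, measurable, supported in $B(0,a)$ and not a.e. zero.
* **(P)** $V=\sum_iW(\cdot-\omega_i)$, where $W(x)=\min(1,|x|^{-\alpha})$, $\alpha>d$ and $\alpha\neq d+2$.

We call (P) with $\alpha<d+2$ the *heavy* case, and all the other cases *light*.

Put $\Lambda_L=(-L/2,L/2)^d$. For a bounded open set $D$, let $\lambda_1(D)\le\lambda_2(D)\le\cdots$ be the Dirichlet eigenvalues of $H$ in $D$, and let $n(D,E)=\#\{k:\lambda_k(D)\le E\}$. By superadditivity, the integrated density of states is
$$N(E)=\lim_{L\to\infty}L^{-d}\,\mathbb E\,n(\Lambda_L,E)=\sup_L L^{-d}\,\mathbb E\,n(\Lambda_L,E).\tag{1.1}$$

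Let $v_d$ be the volume of the unit ball and $e_d$ its principal Dirichlet eigenvalue for $-\frac12\Delta$. Define
$$I(E)=\begin{cases}v_d(e_d/E)^{d/2}&\text{in the light cases},\\ \sup_{s>0}(a_1s^{d/\alpha}-sE),\quad a_1=v_d\Gamma(1-d/\alpha),&\text{in the heavy case}.\end{cases}$$
Thus $I(E)=c_IE^{-\kappa}$, with $\kappa=d/2$ and $\kappa=d/(\alpha-d)$ respectively. The classical Lifshitz asymptotics [DV, Na, Pa] is
$$\log N(E)=-(1+o(1))I(E),\qquad E\downarrow0.\tag{1.2}$$

Set $\tau(E)=-I'(E)=\kappa I(E)/E$. In the heavy case also set
$$\Omega(E)=\sqrt{2C_*}\;\tau(E)^{-\frac{\alpha-d+2}{2\alpha}},\qquad C_*=\tfrac{\alpha v_d}{2}\,\Gamma\!\left(\tfrac{2\alpha-d+2}{\alpha}\right).$$
Finally, we define a profile $f_E$. In the light cases it is the normalized nonnegative Dirichlet ground state of the centred ball of volume $I(E)$. In the heavy case it is $(\Omega/\pi)^{d/4}e^{-\Omega|x|^2/2}$.

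### 1.2 Previous results

**The spectrum.** Fukushima [F1] found the second term of (1.2) in the heavy case. The error in $\log N$ still diverges, so this does not resolve individual eigenvalues.

For (H) and (S), Sznitman obtained the leading asymptotics of $\lambda_1(\Lambda_T)$ and bounds on its fluctuations [S1, S2]. For (H) he proved in [S3] that the spectral gap is at least of order $(\log T)^{-1-2/d}$, and predicted that this is its true order.

Limit laws for the extreme eigenvalues are known in dimension one [GMS], and for lattice potentials with sufficiently heavy unbounded tails (see [BK] and its references). To my knowledge, none was known for Poissonian obstacles in $d\ge2$.

**The paths.** Fukushima [F2] proved *annealed* localization in the heavy case. The *quenched* problem is posed in [F1].

For (S), Sznitman showed that the quenched path ends in one of $t^{o(1)}$ islands [S2]. For Bernoulli obstacles on $\mathbb Z^d$, Ding and Xu [DX] reduced this to one island, and Ding, Fukushima, Sun and Xu [DFSX] found the profile inside it. These works give no limit law for the position of the island or for the survival probability.

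Biskup, König and dos Santos [BKS] obtained such laws, and aging, for lattice potentials with doubly exponential tails. They left open the classes in which the islands grow with time, as they do here.

### 1.3 Results

**Theorem 1 (ratio limit).** In (H), (S) and (P), for every $x\in\mathbb R$,
$$\lim_{E\downarrow0}\frac{N(E+x/\tau(E))}{N(E)}=e^x.$$

Let $E_T=\inf\{E:T^dN(E)\ge1\}$ and $\tau_T=\tau(E_T)$. By (1.2),
$$I(E_T)\sim d\log T,\qquad \tau_T\sim\kappa c_I^{-1/\kappa}(d\log T)^{1+1/\kappa}.$$

**Theorem 2 (Poisson statistics).** In (H), (S) and (P) there are random points $y_k\in\Lambda_T$ such that, for each fixed $n$ and as $T\to\infty$:

1. The family $\big(y_k/T,\ \tau_T(\lambda_k(\Lambda_T)-E_T)\big)_{k\le n}$ converges in law to the $n$ lowest points of a Poisson process on $\Lambda_1\times\mathbb R$ with intensity $dz\,e^xdx$.
2. Up to sign, the $L^2$ distance between the $n$-th normalized eigenfunction and $f_{E_T}(\cdot-y_n)$ tends to $0$ in probability.

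In particular,
$$\mathbb P\big(\tau_T(\lambda_1-E_T)>x\big)\to e^{-e^x},\qquad \mathbb P\big(\tau_T(\lambda_2-\lambda_1)>x\big)\to e^{-x}\quad(\text{the latter for }x\ge0).$$
For (H), the gap is therefore asymptotically exponential with mean $\frac2d\,e_dv_d^{2/d}(d\log T)^{-1-2/d}$. This proves Sznitman's prediction.

Now consider (S) or (P). Let $X$ be Brownian motion, with law $\mathbf P_x$, and put
$$\mathcal V_t=\int_0^tV(X_s)\,ds,\qquad u(t)=\mathbf E_0[e^{-\mathcal V_t}],\qquad dQ_t=u(t)^{-1}e^{-\mathcal V_t}d\mathbf P_0.$$
Let $\beta$ be the quenched Lyapunov norm, recalled in (2.3), and let $r_t=t/\tau_t$. Take a Poisson process on $\mathbb R^d\times\mathbb R$ with intensity $dz\,e^xdx$. For $\theta>0$, let $\mathsf m_\theta$ be the minimum of $\beta(z)+\theta x$ over its points, and let $\mathsf z_\theta$ be the $z$-coordinate of the minimizer.

**Theorem 3 (one island).** In (S) and (P) there are a constant $K$ and points $Z_t=Z_t(\omega)$ such that, as $t\to\infty$:

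1. For every $\epsilon\in(0,1)$,
$$Q_t\Big(\sup_{\epsilon t\le s\le t}|X_s-Z_t|\le(\log t)^K\Big)\to1\quad\text{in }\mathbb P\text{-probability}.$$
The total variation distance between the $Q_t$-law of $X_{\epsilon t}-Z_t$ and $f_{E_t}^2dx$ tends to $0$ in $\mathbb P$-probability.
2. In the sense of finite-dimensional distributions in $\theta>0$,
$$\Big(\frac{Z_{\theta t}}{r_t},\ \frac{\log u(\theta t)+\theta tE_{r_t}}{r_t}\Big)\Longrightarrow(\mathsf z_\theta,-\mathsf m_\theta).$$
Put $B=\int e^{-\beta}$. The variables $\mathsf z_1$ and $\mathsf m_1$ are independent, $\mathsf z_1$ has density $e^{-\beta}/B$, and $-\mathsf m_1$ has distribution function $\exp(-Be^{-x})$.
3. For $\theta\ge1$,
$$\mathbb P\big(|Z_{\theta t}-Z_t|\le\sqrt t\big)\to\int_0^\infty\frac{v^{d-1}\,dv}{\int_0^\infty w^{d-1}e^{\max\{v-w,\,(v-w)/\theta\}}\,dw}.$$

The critical exponent $\alpha=d+2$ is not covered, and Theorem 3 is not claimed for hard obstacles. The centring $E_T$ is a quantile of $N$, for which we give no explicit expansion.

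### 1.4 The main idea

We never compute $N(E)$. Instead we compare nearby energies by moving the Poisson points along a smooth flow that inflates or deflates the well. To first order in the flow time $s$, the probability of a configuration changes by a factor $e^{-sD}$, where $D$ is the deficit of points in the well. The eigenvalue is multiplied by at most $1-\gamma s$, for some random $\gamma$.

For small fixed $s$ of either sign, the crude asymptotics (1.2) forces $D\approx\kappa\gamma I$. Otherwise the flow would produce low eigenvalues too cheaply. We then use this identity for $s$ of order $1/I$, where it gives the ratio limit.

Expanding the Poisson cloud is an idea of Sznitman [S3], who used it to prove a one-sided deconcentration estimate. The new ingredients are the identity between $D$ and $\gamma$, and the control of contractions. The path decompositions of Section 6 are in the spirit of [S2, DX, BKS].

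## 2. Conventions and quoted results

We write $I=I(E)$, $\tau=\tau(E)$ and $R=I^{1/d}$. The orders of magnitude are:

* in the light cases, $E\asymp R^{-2}$ and $\tau\asymp R^{d+2}$;
* in the heavy case, $E\asymp R^{d-\alpha}$, $\tau\asymp R^\alpha$ and $\tau\Omega\asymp R^{(\alpha+d-2)/2}$. Moreover $I=a_1\tau^{d/\alpha}-\tau E$.

We write $\|\cdot\|$ for the $L^2$ norm and $\mathcal E(f)=\frac12\|\nabla f\|^2+\int Vf^2$. Functions are extended by zero. Ground states are normalized, nonnegative and measurably chosen. "With high probability" (w.h.p.) means with $\mathbb P$-probability tending to one.

Besides (1.2) and textbook facts, we use the following results.

**Heavy case.** By [F1, Theorem 3],
$$\log N(E)=-I-(d/2+o(1))\,\tau\Omega.\tag{2.1}$$
Fix $\epsilon>0$. By [F2, Proposition 2.2], uniformly over probability measures $\mu$ whose support has diameter $O(R^{1-\epsilon})$,
$$\log\mathbb E\,e^{-\tau\langle\mu,V\rangle}=-a_1\tau^{d/\alpha}-(\tfrac12+o(1))\,\tau\Omega^2\operatorname{Var}\mu+o(1),\tag{2.2}$$
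where $\operatorname{Var}\mu=\min_y\int|x-y|^2\mu(dx)$.

**Shape theorem.** Let $S_y$ be the hitting time of $\bar B(y,1)$, and let $e(y)=\mathbf E_0[e^{-\mathcal V_{S_y}};S_y<\infty]$. There is a deterministic norm $\beta$ such that, almost surely,
$$-\log e(y)=\beta(y)+o(|y|),\qquad |y|\to\infty.\tag{2.3}$$
See [S2, Chapter 5] for (S) and [BL] for (P). In (P), nondegeneracy of $\beta$ follows from (S), since $W\ge1_{B(0,1)}$.

**Faber–Krahn stability.** Let $g_n\in H_0^1(O_n)$ be nonnegative and normalized, with $\limsup|O_n|\le v_d$ and $\limsup\frac12\|\nabla g_n\|^2\le e_d$. Then suitable translates of $g_n$ converge in $L^2$ to the ground state of the unit ball. Indeed, by [BDV] translates of $O_n$ converge in measure to the ball. By Sobolev's inequality no $L^2$ mass escapes, and so every weak $H^1$ limit is a nonnegative minimizer on the ball.

**IMS localization.** If $\sum_j\chi_j^2=1$, then
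$$\sum_j\mathcal E(\chi_jf)=\mathcal E(f)+\tfrac12\int\sum_j|\nabla\chi_j|^2f^2.\tag{2.4}$$

## 3. A well carries only one low eigenvalue

**Proposition 4.** Fix $K,\epsilon>0$. Let $1\le L\le R^K$, and let $\varphi$ be the ground state in $\Lambda_L$. There is $c>0$ such that, for small $E$, the event
$$\{\lambda_2(\Lambda_L)\le E\}\ \cup\ \{\lambda_1(\Lambda_L)\le E,\ \inf_y\|\varphi-f_E(\cdot-y)\|>\epsilon\}$$
has probability at most $e^{-R^c}N(E-1/\tau)$.

### 3.1 The light cases

Let $W_0=W$ in (S), $W_0=1_{B(0,a)}$ in (H), and $W_0=1_{B(0,1)}$ in (P). For $f$ in the form domain,
$$\sum_i\int W_0(\cdot-\omega_i)f^2\le\int Vf^2.$$
In (H) both sides vanish.

Tile space by cubes of side $m=R^{1/(d+2)}$. Let $U$ be the union of the cubes that meet $\Lambda_L$ and contain no Poisson point. Since $m^d\ge R^{1/2}$, a union bound over sets of $\lceil v/m^d\rceil$ cubes gives
$$\mathbb P(|U|\ge v)\le\exp\{-(1-R^{-1/3})v\}.\tag{3.1}$$

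Suppose a cube contains a point $\omega_i$. Let $Q$ be the concentric cube of side $3m$, and $\bar f$ the mean of $f$ on $Q$. Then
$$\bar f^2\int W_0\le2\int W_0(\cdot-\omega_i)f^2+C\int_Q(f-\bar f)^2.$$
Poincaré's inequality gives $\int_Qf^2\le Cm^{d+2}\int_Q(|\nabla f|^2+Vf^2)$. Summing over cubes, every normalized $f$ in the form domain on $\Lambda_L$ with $\mathcal E(f)\le E$ satisfies
$$\int_{U^c}f^2\le C/R.\tag{3.2}$$

Next, let $|U'|\le v$, and let $g\in H^1(\mathbb R^d)$ satisfy $\|g\|\ge1-CR^{-1/2}$ and $\|g1_{U'^c}\|\le CR^{-1/2}$. Put $\tilde g=(|g|-R^{-1/4}v^{-1/2})_+$. Then
$$|\{\tilde g>0\}|\le(1+CR^{-1/2})v,\qquad \big\||g|-\tilde g\big\|\le CR^{-1/4}.$$
The Faber–Krahn inequality applied to $\tilde g$ yields
$$\tfrac12\|\nabla g\|^2\ge(1-CR^{-1/4})\,E\,(I/v)^{2/d}.\tag{3.3}$$

If $\lambda_2\le E$, there are normalized functions $f_1,f_2$ with $f_1f_2=0$ and $\mathcal E(f_j)\le E$. To find them, take the positive and negative parts of a second eigenfunction. If that eigenfunction has one sign, take it together with $\varphi$. Applying (3.2) and (3.3) to $f_j$, with $U'=U\cap\{f_j\ne0\}$, gives $|U|\ge(2-o(1))I$.

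Fix a small $\sigma>0$ and suppose $|U|\le(1+\sigma)I$. Then $\lambda_2>E$ by the previous paragraph. If $\lambda_1\le E$, the truncation $\tilde\varphi$ has Dirichlet quotient at most $(1+o(1))E$ and support of volume at most $(1+\sigma+o(1))I$. By Faber–Krahn stability, $\varphi$ is within $\epsilon$ of a translate of $f_E$, provided $\sigma$ and $E$ are small.

By (3.1) and (1.2), the event $\{|U|>(1+\sigma)I\}$ satisfies the required probability bound. ∎

### 3.2 The heavy case

Fix small $\sigma,\eta>0$. Put $q=(1-\eta)\Omega^2/2$ and $\Sigma=\{x\in\Lambda_L:V(x)\le E+\Omega/\eta\}$. Choose $\epsilon_1>0$ with $d-2\epsilon_1>(\alpha+d-2)/2$.

Where $V<1$, it equals $V^0=\sum_i|\cdot-\omega_i|^{-\alpha}$. Let $g(z)=1-\exp(-|z|^{-\alpha}/2)$ and $w=\tau^{-1/\alpha}(x-y)$. The formula for the Laplace functional gives
$$-\log\mathbb E\,e^{-\tau(V^0(x)+V^0(y))/2}=\tau^{d/\alpha}\big(a_1+\tfrac12\|g-g(\cdot-w)\|^2\big).$$
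By Plancherel's theorem, $\|g-g(\cdot-w)\|^2\ge c\min(1,|w|^2)$. So for $|x-y|\ge R^{1-\epsilon_1}$, the exponential Chebyshev inequality gives
$$\mathbb P\big(V(x),V(y)\le E+2\Omega/\eta\big)\le\exp(-I-cR^{d-2\epsilon_1}).$$
In the same way, (2.2) gives, for $\mu$ with support of diameter $O(R^{1-\epsilon_1})$,
$$\mathbb P\big(\langle\mu,V\rangle\le E-\tfrac{d+\sigma}2\Omega+q\operatorname{Var}\mu\big)\le2\exp\big(-I-\tfrac{d+\sigma}2\tau\Omega\big).$$

Apply these two bounds to all points of a grid in $\Lambda_L$, and to all measures on at most $d+1$ grid points whose weights also lie in a grid. Take both meshes to be a large negative power of $R$. There are polynomially many events. By (2.1), their union has probability at most $e^{-R^c}N(E-1/\tau)$.

Since $|\nabla V|\le\alpha V$, rounding to the grids causes errors $o(\Omega)$. Hence, outside the union, $\Sigma$ has diameter at most $2R^{1-\epsilon_1}$, and
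$$\langle\mu,V\rangle-q\operatorname{Var}\mu\ge E':=E-(d/2+\sigma)\Omega$$
for every $\mu$ supported on at most $d+1$ points of $\Sigma$.

For $x_0,\dots,x_d\in\Sigma$, the minimax theorem now gives
$$\max_y\min_j\big(V(x_j)-q|x_j-y|^2\big)=\min_\mu\big(\langle\mu,V\rangle-q\operatorname{Var}\mu\big)\ge E',$$
where $\mu$ ranges over probability measures on these points. So any $d+1$ of the closed balls $\{y:q|x-y|^2\le V(x)-E'\}$, $x\in\Sigma$, intersect. By Helly's theorem, all of them have a common point $y$. Therefore
$$V(x)\ge E'+\min\{\Omega/\eta,\ q|x-y|^2\}\qquad\text{on }\Lambda_L.$$

After rescaling space around $y$ by $\Omega^{-1/2}$, this says that $H\ge E'+\Omega h_\eta$ as forms, where
$$h_\eta=-\tfrac12\Delta+\min\{1/\eta,\ (1-\eta)|x|^2/2\}.$$
As $\eta\downarrow0$, the first two eigenvalues of $h_\eta$ increase to $d/2$ and $d/2+1$, and its ground state converges to that of the harmonic oscillator. Choose $\eta$ so that all three errors are at most $\sigma$.

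Then $\lambda_2\ge E+(1-2\sigma)\Omega>E$. If $\lambda_1\le E$, the rescaled $\varphi$ has $h_\eta$-energy at most $d/2+\sigma$. The spectral gap of $h_\eta$ then gives $\|\varphi-f_E(\cdot-y)\|\le C\sqrt\sigma$. ∎

### 3.3 From $N$ to a probability

**Corollary 5.** Fix $K$. There is $\delta=\delta(E)=o(1/\tau)$ such that, uniformly for $R^{d+3}\le L\le R^K$,
$$(1-o(1))L^dN(E-\delta)\le\mathbb P(\lambda_1(\Lambda_L)\le E)\le L^dN(E).$$

*Proof.* The upper bound follows from (1.1), and holds for all $L$ and $E$.

For the lower bound let $\ell=R^{d+2}$. Use (2.4) with cutoffs supported in cubes of side $L$ centred on $(L-\ell)\mathbb Z^d$, chosen so that $\sum|\nabla\chi_j|^2\le C\ell^{-2}=:\delta$. The min–max principle gives
$$(L-\ell)^dN(E-\delta)\le\mathbb E\,n(\Lambda_L,E)\le\mathbb P(\lambda_1\le E)+CL^d\,\mathbb P(\lambda_2\le E).$$
The last term is $o(L^dN(E-\delta))$ by Proposition 4. ∎

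## 4. Proof of Theorem 1

Throughout this section $L=R^{d+3}$, $A=\{\lambda_1(\Lambda_L)\le E\}$, and $\varphi$ is the ground state in $\Lambda_L$. By Corollary 5 and (1.2), $\mathbb P(A)=e^{-(1+o(1))I}$. We call an event *typical* if its conditional probability given $A$ tends to one.

Let $\mathcal M$ be the following event, concerning the grid cubes that meet $\Lambda_{2L}$:

* every unit cube contains at most $\log R$ points;
* every cube of side $h\in\{R^{1/(d+2)},R\}$ contains at most $2h^d$ points.

Poisson tail bounds give $\mathbb P(\mathcal M)\to1$. Both $A$ and $\mathcal M$ are decreasing events, so $\mathcal M$ is typical by the Harris–FKG inequality [LP].

### 4.1 The deficit

Fix a smooth radial function $\psi$ with $0\le\psi\le1$, supported in $B(0,1/2)$, with integral $c_0>0$. For $\rho\in(0,1)$, let $\mathcal Z$ be the set of $z\in\rho R\mathbb Z^d$ for which the cube $z+\Lambda_{\rho R}$ meets $\Lambda_L$. Put
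$$\psi_z(x)=\psi\Big(\frac{x-z}{\rho R}\Big),\qquad D_z=\int\psi_z-\sum_i\psi_z(\omega_i).$$

**Lemma 6.** There are constants $\rho,\delta_0,K_0>0$ such that, typically,
$$\max_{z\in\mathcal Z}D_z\ge2\delta_0I\qquad\text{and}\qquad\#\{z\in\mathcal Z:D_z\ge\delta_0I\}\le K_0.$$

*Proof.* We show that for small $\rho$, on $A\cap\mathcal M$, some cube $Q=z+\Lambda_{\rho R}$ with $z\in\mathcal Z$ contains at most $c_0|Q|/2$ points. This gives the first claim with $\delta_0=c_0\rho^d/4$.

In the heavy case, $V(x)\le E$ for some $x\in\Lambda_L$. The cube containing $x$ has at most $E(\sqrt d\rho R)^\alpha\le C\rho^{\alpha-d}|Q|$ points, which is enough.

In the light cases, suppose that no such cube exists. On $\mathcal M$, every $Q$ then satisfies $|Q\setminus U|\ge c_0|Q|/5$. By Poincaré's inequality,
$$\int_Q\varphi^2\le C\rho^2R^2\int_Q|\nabla\varphi|^2+C\int_{Q\setminus U}\varphi^2,$$
with $C$ independent of $\rho$. Summing and using (3.2) gives $1\le C\rho^2+o(1)$. This is false for small $\rho$.

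For the second claim, the $D_z$ are independent and $\mathbb P(D_z\ge\delta_0I)\le e^{-cI}$. The probability that more than $K_0$ of these events occur is at most $(|\mathcal Z|e^{-cI})^{K_0}$, which is below $e^{-2I}$ for large $K_0$. ∎

### 4.2 The flows

For $z\in\mathcal Z$ define the vector field
$$Y_z(x)=(x-z)\int_0^1\psi_z\big(z+v(x-z)\big)v^{d-1}\,dv.$$
It satisfies $\operatorname{div}Y_z=\psi_z$, $|Y_z|\le CR$, $|\nabla Y_z|\le C$ and $|\nabla^2Y_z|\le C/R$.

Let $\Phi_s=\Phi^z_s$ be its flow. We take $|s|\le s_0$, where the constant $s_0$ is small enough that $|\Phi_sx-x|\le R/2$. Uniformly in space,
$$\nabla\Phi_s=\mathrm{Id}+s\nabla Y_z+O(s^2).\tag{4.1}$$
The Jacobian $J_s$ satisfies
$$\log J_s=\int_0^s\psi_z\circ\Phi_v\,dv=s\psi_z+O(s^2)1_{B(z,R)}.$$

The map $\Phi_s$ sends a Poisson process of intensity $J_s$ to one of intensity $1$. The former has density $e^{-\int(J_s-1)}\prod_iJ_s(\omega_i)$ with respect to $\mathbb P$. Hence, for every event $F\subset\mathcal M$,
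$$\mathbb P(\Phi_s^zF)=\mathbb E\big[1_F\exp\{-sD_z+O(s^2I)\}\big].\tag{4.2}$$

The flow moves the centres of the obstacles but does not deform the obstacles themselves. In (H) and (S), the next lemma controls the resulting error.

**Lemma 7.** In (H) and (S), typically,
$$G:=\sum_i\|\varphi\|_{H^1(B(\omega_i,3a))}^2\le CER^{-1/4}\log R.$$

*Proof.* Emptying a ball of radius $(e_d/E)^{1/2}+a$ shows that $\mathbb P(A)\ge e^{-I-CR^{d-1}}$. By (3.1), the bound $|U|\le(1+R^{-1/4})I$ is therefore typical. Assume it, together with $A\cap\mathcal M$.

Write $\varphi=g+h$, where $g$ is the projection of $\varphi$ onto the Fourier modes $|\xi|\le R^{-1/2}$. Then $\|h\|^2\le2ER\le C/R$ and $\|\nabla^2g\|^2\le2E/R$. By (3.2), the inequality (3.3) applies to $g$. It gives $\frac12\|\nabla g\|^2\ge E(1-CR^{-1/4})$. Since $\nabla g$ and $\nabla h$ are orthogonal,
$$\tfrac12\|\nabla h\|^2+\int V\varphi^2\le CER^{-1/4}.$$

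Let $B_i=B(\omega_i,3a)$. By Poincaré's inequality there is an affine function $p_i$ with
$$\|\varphi-p_i\|^2_{H^1(B_i)}\le C\int_{B_i}\big(|\nabla^2g|^2+|\nabla h|^2\big).$$
On the finite-dimensional space of affine functions, $(\int W_0p^2)^{1/2}$ is a norm. Consequently
$$\|\varphi\|^2_{H^1(B_i)}\le C\int W_0(\cdot-\omega_i)\varphi^2+C\int_{B_i}\big(|\nabla^2g|^2+|\nabla h|^2\big).$$
Sum over the balls that meet $\Lambda_L$. On $\mathcal M$ they overlap at most $C\log R$ times. ∎

**Lemma 8.** There is a deterministic $\epsilon_R\to0$ such that, typically, for every $z\in\mathcal Z$ there is $\gamma_z=\gamma_z(\omega)\in[-C,C]$ with
$$\lambda_1(\Lambda_{L+R};\Phi^z_s\omega)\le E\big(1-\gamma_zs+Cs^2+\epsilon_R|s|\big)\qquad\text{for all }|s|\le s_0.$$

*Proof.* For $f$ supported in $\bar\Lambda_L$, the function $f_s=f\circ\Phi_{-s}$ is supported in $\bar\Lambda_{L+R}$. By (4.1),
$$\begin{aligned}\|f_s\|^2&=\|f\|^2+s\int\psi_zf^2+O(s^2\|f\|^2),\\ \|\nabla f_s\|^2&=\|\nabla f\|^2+s\int\big(\psi_z|\nabla f|^2-2\langle\nabla f,\nabla Y_z\nabla f\rangle\big)+O(s^2\|\nabla f\|^2).\end{aligned}\tag{4.3}$$
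In each model we bound a Rayleigh quotient, and define $-E\gamma_z$ to be its first-order coefficient in $s$.

*Model (P).* By (4.1), $|\Phi_sx-\Phi_sy|=|x-y|(1+sb(x,y)+O(s^2))$ with $b$ bounded. Since $W$ is the minimum of $1$ and $|\cdot|^{-\alpha}$,
$$W(\Phi_sx-\Phi_sy)\le W(x-y)\big(1-\alpha s\,b(x,y)1_{|x-y|>1}+Cs^2\big).$$
Set $y=\omega_i$, multiply by $\varphi(x)^2J_s(x)$, integrate, and sum over $i$. The potential energy of $\varphi_s$ in the configuration $\Phi_s\omega$ is then at most $\int V\varphi^2+sb'+CEs^2$, where $|b'|\le CE$ and $b'$ does not depend on $s$. With (4.3) this proves the claim.

*Model (S).* The potential energy of $\varphi_s$ in $\Phi_s\omega$ equals
$$\sum_i\int W(y)\,\varphi^2(\zeta^i_s(y))\,dy,\qquad\zeta^i_s(y)=\Phi_{-s}(\Phi_s\omega_i+y).$$
With $w=\Phi_s\omega_i+y$ we have
$$\partial_s\zeta^i_s(y)=\nabla\Phi_{-s}(w)\,[Y_z(\Phi_s\omega_i)-Y_z(w)],$$
which is bounded for $|y|\le a$. Also, $\zeta^i_s$ maps $B(0,a)$ injectively into $B(\omega_i,2a)$, with Jacobian at least $1/2$. So the potential energy differs from $\int V\varphi^2$ by at most
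$$C|s|\sum_i\int_{B(\omega_i,2a)}|\nabla\varphi^2|\le C|s|G.$$
Now use (4.3) and Lemma 7.

*Model (H).* The zero extension of $\varphi$ satisfies $-\Delta\varphi\le2E\varphi$ weakly on $\mathbb R^d$. The local bound for subsolutions gives
$$M_i:=\sup_{B(\omega_i,2a)}\varphi\le C\|\varphi\|_{L^2(B(\omega_i,3a))}.$$
On the annulus $a<|x-\omega_i|<2a$, let $w$ solve $-\Delta w=1$, with $w=0$ on the inner sphere and $w=1$ on the outer sphere. By the maximum principle,
$$\varphi(x)\le M_iw(x)\le CM_i(|x-\omega_i|-a)\quad\text{on this annulus}.$$

Let $s\ne0$ and $\eta=C_1|s|$, with $C_1$ a large constant. Take a cutoff $0\le\chi\le1$ that vanishes within distance $a+\eta$ of $\omega$, equals $1$ beyond distance $a+2\eta$, and satisfies $|\nabla\chi|\le1/\eta$. Then
$$\int|\nabla\chi|^2\varphi^2\le\eta^{-2}\sum_iC\eta^3M_i^2\le C|s|G.$$
For $f=\chi\varphi$, the eigenvalue equation gives
$$\mathcal E(f)=\lambda_1\|f\|^2+\tfrac12\int|\nabla\chi|^2\varphi^2\le E\|f\|^2+C|s|G.$$

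Moreover $\|f-\varphi\|_{H^1}^2\le CG=o(E)$. So the first-order coefficient of the Rayleigh quotient of $f_s$, computed from (4.3), differs from that of $\varphi_s$ by $o(E)$, uniformly in $s$. Finally, by (4.1) and the choice of $C_1$, the function $f_s$ vanishes near all obstacles of $\Phi_s\omega$. It is therefore an admissible test function. ∎

### 4.3 The identity between deficit and slope

**Lemma 9.** For each $\epsilon>0$, typically, $|\kappa\gamma_z-D_z/I|\le\epsilon$ for all $z\in\mathcal Z$.

*Proof.* We may assume $\epsilon$ is small. Work on the part of $A\cap\mathcal M$ where Lemma 8 holds. There $(\gamma_z,D_z/I)$ lies in a fixed bounded set, which we cover by finitely many squares of side $\epsilon^2$.

Fix $z$, and fix a square containing a point $(g,v)$ with $|\kappa g-v|>\epsilon$. Let $F$ be the event that $(\gamma_z,D_z/I)$ lies in this square. Put $s=c_1\epsilon\operatorname{sign}(\kappa g-v)$.

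By Lemma 8, (1.1), (1.2) and the inequality $(1+y)^{-\kappa}\ge1-\kappa y$,
$$\mathbb P(\Phi^z_sF)\le\exp\{-I(1+\kappa gs-C|s|\epsilon^2-Cs^2-o(1))\}.$$
By (4.2),
$$\mathbb P(\Phi^z_sF)\ge\mathbb P(F)\exp\{-I(sv+|s|\epsilon^2+Cs^2)\}.$$
For a small constant $c_1$, these bounds give $\mathbb P(F)\le e^{-(1+c\epsilon^2)I}$. The sum over the squares and over the polynomially many $z$ is $o(\mathbb P(A))$. ∎

### 4.4 Microscopic deformations

Fix $x\in\mathbb R$ and $0<\epsilon<\delta_0/4$. The constants below do not depend on $\epsilon$, and are uniform for bounded $x$. Let $A'\subset A\cap\mathcal M$ be the typical event on which Lemmas 6, 8 and 9 hold.

The flow we use will depend on the configuration, so we must ensure that the images do not overlap. For $\sigma\in[0,1)$ and any configuration, put
$$k_z=\lfloor D_z/(\epsilon I)+\sigma\rfloor.$$
The *label* of the configuration is $(z,k)$, where $k=\max_{z'\in\mathcal Z}k_{z'}$ and $z$ is the lexicographically first maximizer.

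Call $\omega\in A'$ *robust* if $D_z/(\epsilon I)+\sigma$ is at distance at least $\epsilon$ from $\mathbb Z$ for every $z$ with $D_z\ge\delta_0I$. There are at most $K_0$ such $z$. Averaging over $\sigma$, we can therefore fix a deterministic $\sigma$ for which
$$\mathbb P(\text{robust})\ge(1-2K_0\epsilon)\,\mathbb P(A').$$

Let $F_{z,k}$ be the set of robust configurations with label $(z,k)$. On this set,
$$k\epsilon\ge\delta_0,\qquad D_z/I=k\epsilon+O(\epsilon),\qquad\kappa\gamma_z=k\epsilon+O(\epsilon).$$
Put $s_k=-x/(k\epsilon I)$ and $F'_{z,k}=\Phi^z_{s_k}F_{z,k}$. These images have three properties.

**(a)** By (4.2), $\mathbb P(F'_{z,k})\ge e^{x-C\epsilon}\,\mathbb P(F_{z,k})$.

**(b)** By Lemma 8 and $E/(\kappa I)=1/\tau$, on $F'_{z,k}$ we have $\lambda_1(\Lambda_{L+R})\le E+(x+C\epsilon)/\tau$.

**(c)** The sets $F'_{z,k}$ are pairwise disjoint. Indeed, every point moves by $O(R/I)$, so on $\mathcal M$ every $D_{z'}$ changes by $O(1)$. If $D_{z'}\ge\delta_0I$, robustness shows that $k_{z'}$ is unchanged. Every other $k_{z'}$ remains at most $\delta_0/\epsilon+2$, whereas $k\ge2\delta_0/\epsilon-1$. So every configuration in $F'_{z,k}$ still has label $(z,k)$.

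Summing over labels and using Corollary 5,
$$(L+R)^dN\Big(E+\frac{x+C\epsilon}\tau\Big)\ge\sum_{z,k}\mathbb P(F'_{z,k})\ge e^{x-C\epsilon}(1-2K_0\epsilon-o(1))\,L^dN(E-\delta).$$
Recall that $N$ is monotone, $\delta=o(1/\tau)$, and $\tau(E+O(1/\tau))\sim\tau(E)$. Since $\epsilon$ is arbitrary, we obtain
$$\liminf_{E\downarrow0}\frac{N(E+x/\tau(E))}{N(E)}\ge e^x\qquad\text{for every }x\in\mathbb R.$$
Apply this inequality at the energy $E+x/\tau(E)$, with $-x-\epsilon$ in place of $x$. It bounds the limsup of the same ratio by $e^{x+\epsilon}$. Theorem 1 follows. ∎

We record two consequences. In the range of Corollary 5,
$$\mathbb P(\lambda_1(\Lambda_L)\le E)\sim L^dN(E).\tag{4.4}$$
Also, iterating Theorem 1 with $x=-1$, and using that $\tau$ is decreasing, we get for small $E$
$$N(E-y/\tau)\le Ce^{-y/2}N(E)\qquad\text{for all }y\ge0.\tag{4.5}$$

## 5. Proof of Theorem 2

Let $E=E_T$. By Theorem 1 and the definition of $E_T$, we have $T^dN(E+x/\tau)\to e^x$.

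Tile $\mathbb R^d$ by *cells* of side $L=R^{K_1}$, where $K_1\ge d+4$. Let $Q_j$ be the open cube of side $L-2L/R$ concentric with the $j$-th cell. Let $\mu_j=\lambda_1(Q_j)$, with ground state $\varphi_j$. Let $y_j\in\bar Q_j$ minimize $\|\varphi_j-f_E(\cdot-y)\|$. Finally, let $\tilde\mu_j$ be the principal eigenvalue in $Q_j$ computed from the Poisson points of the $j$-th cell only. The $\tilde\mu_j$ are i.i.d.

In (H) and (S), $\tilde\mu_j=\mu_j$. In (P), $\tilde\mu_j\le\mu_j\le\tilde\mu_j+\xi_j$, where $\xi_j$ is the sum of $\operatorname{dist}(\omega_i,Q_j)^{-\alpha}$ over the points outside the cell. The variable $\xi_j$ is independent of $\tilde\mu_j$, and
$$\mathbb E\,\xi_j\le CR^d(L/R)^{d-\alpha}=o(1/\tau)$$
once $K_1$ is large enough. Hence, for any $E'$ and $\epsilon>0$,
$$\mathbb P(\mu_j\le E')\le\mathbb P(\tilde\mu_j\le E')\le(1+o(1))\,\mathbb P(\mu_j\le E'+\epsilon/\tau).$$

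By (4.4), the nested events $\{\mu_j\le E+x/\tau\}$ and $\{\tilde\mu_j\le E+x/\tau\}$ both have probability $(1+o(1))e^x(L/T)^d$. Fix $M$ and $x$. W.h.p. the two events agree for all cells in $\Lambda_{MT}$. The Poisson limit theorem for independent variables therefore shows that
$$\sum_{Q_j\subset\Lambda_{MT}}\delta_{(y_j/T,\ \tau(\mu_j-E))}\ \Longrightarrow\ \text{Poisson}(dz\,e^xdx)\tag{5.1}$$
on every set $\Lambda_M\times(-\infty,x]$.

The functions $\varphi_j$ have disjoint supports, so
$$n(\Lambda_{MT},E+x/\tau)\ge\#\{j:Q_j\subset\Lambda_{MT},\ \mu_j\le E+x/\tau\}.$$
The expectation of the right side tends to $M^de^x$. By (1.1), the expectation of the left side is at most $M^de^x+o(1)$. Thus the two sides are equal w.h.p.

Number the cubes in $\Lambda_{MT}$ so that $\mu_1\le\mu_2\le\cdots$. Using a fine finite set of values of $x$, we conclude that for each $k$,
$$\tau\big(\mu_k-\lambda_k(\Lambda_{MT})\big)\to0\quad\text{in probability}.\tag{5.2}$$
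With $M=1$ this proves part 1. If $x_1<x_2$ are the lowest points of the limit process, then $e^{x_1}$ and $e^{x_2}$ are the first two points of a unit Poisson process on $\mathbb R_+$. This gives the stated laws of $\lambda_1$ and of the gap.

For part 2, expand $\varphi_k=\sum_ic_i\phi_i$ in the eigenfunctions $\phi_i$ of $\Lambda_{MT}$. Suppose inductively that $\|\phi_i-\varphi_i\|\to0$ for $i<k$, with suitable signs. Then $c_i\to0$ for $i<k$, by orthogonality. By (5.2),
$$\sum_ic_i^2\,\tau(\lambda_i-\lambda_k)\to0.$$
The terms with $i<k$ tend to zero, and $\tau(\lambda_{k+1}-\lambda_k)$ has an a.s. positive limit in law. Hence $\sum_{i>k}c_i^2\to0$, which completes the induction.

Finally, apply Proposition 4 at the energy $E+x/\tau$ and take a union bound over the cubes. It gives
$$\|\varphi_k-f_E(\cdot-y_k)\|\to0\quad\text{in probability}.\tag{5.3}$$
This proves Theorem 2. ∎

## 6. Proof of Theorem 3

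Fix $\theta>0$. We use the objects of Section 5 with $T=r=r_t$. Thus $E=E_r$ and $t/\tau\sim r$, while $L$ and $\tau$ are bounded by powers of $\log t$. The symbol $\Gamma$ denotes a quantity of the form $\exp\{(\log t)^C\}$, where $C$ may change from line to line.

For an open set $D$, let $T_D$ be the exit time. Let $p^D_s$ be the kernel of $e^{-sH_D}$, where $H_D$ is $H$ with Dirichlet conditions outside $D$. Write $p_s$ when $D=\mathbb R^d$.

### 6.1 Elementary bounds

The $L^2\to L^\infty$ bound for the heat semigroup gives, for $D\subset\Lambda_t$ and $0\le\mu\le\min(\lambda_1(D),1)$,
$$\sup_x\mathbf E_x[e^{-\mathcal V_s};T_D>s]\le Ct^{d/2}e^{-\mu s},\qquad s\ge0.\tag{6.1}$$
It also shows that ground states with eigenvalue at most $1$ are bounded by a constant.

W.h.p. we have $\lambda_1(\Lambda_t)\ge E/2$, by (1.1) and (1.2). W.h.p. we also have $\sup_{\Lambda_{3t}}V\le(\log t)^2$, because the supremum of $V$ over a unit cube has exponential moments. Assume both bounds.

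The Brownian bridge formula then gives, for $x,x',w\in\Lambda_{2t}$ with $|x-x'|\le CL$,
$$p_1(x,x')\ge\Gamma^{-1},\qquad p_1(x,w)\le\Gamma\,p_2(x',w).\tag{6.2}$$
For the second bound, use $|x'-w|^2\le2|x-w|^2+2|x-x'|^2$. The first bound also holds for $p_1^D$ if $D$ contains the $L$-neighbourhood of the segment $[x,x']$.

### 6.2 The cost of travel

The next lemma says that the wells met along the way do not reduce the cost of travel.

**Lemma 10.** Fix $\epsilon\in(0,1)$. W.h.p., for all open $D\subset\Lambda_t$, all $0\le\mu\le\min(\lambda_1(D),2E)$ and all stopping times $S$,
$$\mathbf E_0\big[e^{\mu S-\mathcal V_S+(1-\epsilon)\beta(X_S)};\ S\le T_D\wedge\theta t\big]\le\Gamma.$$

*Proof.* Decompose according to the integer $n$ with $S\in(n,n+1]$. Brownian displacements in unit time have Gaussian tails. It therefore suffices to bound by $\Gamma$, for integers $n\le\theta t$ and cells $C^*$ meeting $\Lambda_t$, the quantity
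$$\mathbf E_0\big[e^{\mu n-\mathcal V_n+(1-\epsilon)\beta(X_n)};\ T_D>n,\ X_n\in C^*\big].\tag{6.3}$$
Let $p=3/\epsilon$.

*Step 1: clearings are sparse.* For $z\in L\mathbb Z^d$, call $z+\Lambda_{2L}$ a *clearing* if its principal eigenvalue, computed from the points in $z+\Lambda_{4L}$ only, is at most $4pE$. As in Section 5, this has probability at most $2(2L)^dN(5pE)\le t^{-c}$, where $c=c(p)>0$.

Mark the cells within distance $L$ of a clearing. Mark also the cell containing $0$, and $C^*$. Clearings have finite-range dependence, so a union bound gives constants $b>0$ and $k_0$ with the following property. W.h.p., every ball of radius $t^b$ centred in $\Lambda_{2t}$ meets at most $k_0$ marked cells.

Let $D_0$ be $\Lambda_t$ with the closed clearings removed. By (2.4), $\lambda_1(D_0)\ge4pE-CL^{-2}\ge3pE$.

Let $F$ be the unmarked part of $D$. On $F\times F$, the kernel $p_1^{\Lambda_t}-p_1^{D_0}$ is nonnegative and symmetric, and its row integrals are at most $Ce^{-cL^2}$. By Schur's test,
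$$\|1_Fe^{-H_D}1_F\|_{L^2\to L^2}\le e^{-3pE}+Ce^{-cL^2}\le e^{-p\mu}.\tag{6.4}$$

*Step 2: loop erasure.* Consider the sequence $X_0,X_1,\dots,X_n$, and let $C_0$ be the cell of $0$. After the last visit to $C_{i-1}$, wait until the next visit to a marked cell. Call that cell $C_i$ and the waiting time $j_i\ge1$. This produces distinct marked cells $C_0,\dots,C_k=C^*$.

For given $k$, there are at most $t^{C(k+1)}$ choices of the cells and of all the times involved. Fix one choice and apply the Markov property at these deterministic times. We distribute the factor $e^{\mu n}$ among the pieces according to their durations.

By (6.1), each piece from the arrival in $C_i$ to the last visit to $C_i$ contributes at most $t^C$. For the connecting pieces, put
$$q_i=\sup_{x\in C_{i-1}}\mathbf E_x\big[e^{-\mathcal V_{j_i}};\ T_D>j_i,\ X_{j_i}\in C_i\big].$$
By Hölder's inequality and (6.4), the $i$-th connecting piece contributes at most
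$$\sup_x\Big(e^{p\mu j_i}\,\mathbf E_x\big[e^{-\mathcal V_{j_i}};\ T_D>j_i,\ X_1,\dots,X_{j_i-1}\in F\big]\Big)^{1/p}q_i^{1-1/p}\le t^Cq_i^{1-1/p}.$$

*Step 3: two bounds on $\prod q_i$.* By (6.2),
$$q_i\le\Gamma\inf_{x'\in C_{i-1}}\mathbf E_{x'}\big[e^{-\mathcal V_{j_i+1}};\ X_{j_i+1}\in C_i\big].$$
Concatenating these expectations, and covering $C^*$ by unit balls, gives
$$\prod_iq_i\le\Gamma^{k+1}\sup_{y\in C^*}e(y).\tag{6.5}$$

Next let $d_i=\operatorname{dist}(C_{i-1},C_i)$. By the Gaussian bound and (6.1),
$$q_i\le t^C\min\big(e^{-cd_i^2/j_i},\ e^{-Ej_i/2}\big)\le t^Ce^{-c\sqrt E\,d_i}.$$
The cells $C_i$ are distinct and marked. By Step 1, any $k_0$ consecutive $d_i$ therefore sum to at least $t^b/2$. Hence
$$\prod_iq_i\le t^{Ck}\exp\big\{-c\sqrt E\,t^b\lfloor k/k_0\rfloor\big\}.\tag{6.6}$$

Use (6.5) to the power $1-2/p$ and (6.6) to the power $1/p$. This gives
$$\mathbf E_0\big[e^{\mu n-\mathcal V_n};T_D>n,\ X_n\in C^*\big]\le\sup_{y\in C^*}e(y)^{1-2/p}\sum_{k\ge0}\Gamma^{k+1}e^{-c\sqrt E\,t^b\lfloor k/k_0\rfloor}.$$
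The series is at most $\Gamma$. By (2.3), $e(y)\le C(\omega)e^{-(1-1/p)\beta(y)}$ for all $y$, and $C(\omega)\le t$ w.h.p. Since $(1-2/p)(1-1/p)\ge1-\epsilon$, the quantity (6.3) is at most $\Gamma$. ∎

The *weight* of a set $\mathcal A$ of paths is $\mathbf E_0[e^{-\mathcal V_{\theta t}};\mathcal A]$. Let $D$ and $\mu$ be as in Lemma 10. Apply the lemma at a hitting time, and (6.1) afterwards. The paths that stay in $D$ and hit a closed set $F$ during $[0,\theta t]$ have weight at most
$$\Gamma\exp\big\{-\mu\theta t-(1-\epsilon)\inf_F\beta\big\}.\tag{6.7}$$

### 6.3 Selecting the island

**Lower bound.** Let $Q_j\subset\Lambda_t$ with $\mu_j\le1$. Since $\varphi_j\le C$, we have $\int\varphi_j\ge c$. For $x\in\bar B(y_j,1)$, (6.2) gives
$$\mathbf E_x[e^{-\mathcal V_{\theta t+1}}]\ge c\,e^{-\theta t\mu_j}\int p_1(x,w)\varphi_j(w)\,dw\ge\Gamma^{-1}e^{-\theta t\mu_j}.$$
Since $\mathcal V_s$ increases in $s$, the strong Markov property at $S_{y_j}$ yields
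$$u(\theta t)\ge\Gamma^{-1}e(y_j)\,e^{-\theta t\mu_j}.\tag{6.8}$$

Let $Q_*$ minimize $\beta(y_j)+\theta t\mu_j$ among the cubes $Q_j\subset\Lambda_t$. Put
$$Z_t^\theta=y_*,\qquad m_*=\frac{\beta(y_*)+\theta t(\mu_*-E)}r,\qquad Z_t=Z^1_t.$$

**Restriction to a box of size $Mr$.** Let $M$ be a large integer. By (1.1) and (4.5), outside an event of probability at most $C\sum_{k>M}k^de^{-\sqrt k/2}$,
$$\lambda_1(\Lambda_{kr})\ge E-\sqrt k/\tau\qquad\text{for all integers }k>M.$$
This has two consequences.

First, the cubes not contained in $\Lambda_{Mr}$ satisfy $\beta(y_j)+\theta t(\mu_j-E)\ge cMr$. By (5.1), letting $M\to\infty$, we obtain
$$(Z^\theta_t/r,\ m_*)\Longrightarrow(\mathsf z_\theta,\mathsf m_\theta),\tag{6.9}$$
jointly for finitely many values of $\theta$.

Second, apply (6.7) with $D=\Lambda_{kr}\cap\Lambda_t$ and $F=\Lambda_{(k-1)r}^c$, and sum over $k>M$. The paths that leave $\Lambda_t$ have weight at most $Ce^{-ct}$. So the paths that leave $\Lambda_{Mr}$ have total weight at most $e^{-\theta tE-cMr}$. By (6.8) and (2.3), this is $o(u(\theta t))$ with probability as close to one as we wish, if $M$ is large.

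**Competition inside the box.** Number the cubes in $\Lambda_{Mr}$ by increasing $\mu_j$. Write $\lambda_j=\lambda_j(\Lambda_{Mr})$, and let $*$ be the index of $Q_*$. By (5.1) and (5.2), we can choose $J$ large and $g>0$ small so that the following hold with probability as close to one as we wish:

* $*\le J$, and for $j\le J+1$ we have $\tau(\mu_j-\lambda_j)=o(1)$;
* $\lambda_{j+1}\ge\mu_j+g/\tau$ for $j\le J$, and $\lambda_{J+1}\le2E$;
* $\beta(y_j)+\theta t(\mu_j-E)\ge(m_*+g)r$ for $j\le J$, $j\ne*$;
* $\theta t(\lambda_{J+1}-E)\ge(m_*+g)r$;
* the cubes $Q_1,\dots,Q_J$ are at distance at least $gr$ from each other, from $0$, and from $\partial\Lambda_{Mr}$.

Let $D_j=\Lambda_{Mr}\setminus\bigcup_{i<j}\bar Q_i$. The min–max principle gives $\lambda_{j+k-1}\le\max(\mu_{j-1},\lambda_k(D_j))$ for $j\ge2$. Hence
$$\lambda_k(D_j)\ge\lambda_{j+k-1},\qquad j\le J+1.\tag{6.10}$$

A path that stays in $\Lambda_{Mr}$ either stays in $D_{J+1}$, or stays in $D_j$ and hits $\bar Q_j$ for some $j\le J$. Bound the first class by (6.1) and the others by (6.7), using (6.10) and a sufficiently small $\epsilon$. Comparing with (6.8), we find that
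$$\log u(\theta t)=-\theta tE-m_*r+o(r),\tag{6.11}$$
and that every class except $j=*$ has weight $o(u(\theta t))$.

Let $S$ be the hitting time of $\bar Q_*$, and fix a small $\delta>0$. Apply Lemma 10 with $D=D_{*+1}$ and $\mu=\lambda_{*+1}$, and use (6.1) in $D_*$ after time $S$. The paths of class $*$ with $S>\delta t$ have weight at most
$$\Gamma\exp\big\{-\lambda_*\theta t-g\delta t/\tau-(1-\epsilon)\beta(y_*)\big\}.$$
For small $\epsilon$ this is again $o(u(\theta t))$. Thus
$$Q_{\theta t}\big(T_{D_*}>\theta t,\ S\le\delta t\big)\to1.\tag{6.12}$$

### 6.4 Inside the island

Write $D=D_*$ and $\lambda=\lambda_1(D)$, and let $\phi$ be the ground state in $D$. By (6.10), $\lambda_*\le\lambda\le\mu_*$, and both $\lambda_2(D)$ and $\lambda_1(D\setminus\bar Q_*)$ are at least $\lambda+g/\tau$.

It follows that $\|\phi-\varphi_*\|\to0$, and so $\int_{Q_*}\phi\ge c$. The eigenvalue equation and (6.2) then give
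$$\phi\ge\Gamma^{-1}\quad\text{on }\bar Q_*.\tag{6.13}$$

Let $\varrho=\tau(\log t)^3$, and let $w\in D$ be at distance at least $\varrho$ from $Q_*$. Use the identity $\phi(w)=e^{\lambda s}\mathbf E_w[e^{-\mathcal V_s}\phi(X_s);T_D>s]$ with $s=\tau(\log t)^2$, and split according to whether $\bar Q_*$ is hit. By (6.1),
$$\phi(w)\le t^Ce^{-gs/\tau}+Ce^{s-c\varrho^2/s}\le e^{-c(\log t)^2}.\tag{6.14}$$

By the spectral gap, uniformly in $x,w\in D$ and $s\ge\delta t$,
$$p^D_s(x,w)=e^{-\lambda s}\big(\phi(x)\phi(w)+O(e^{-cr})\big).\tag{6.15}$$

In view of (6.12), condition on the path up to a time $S\le\delta t$, with $X_S=x\in\bar Q_*$. By (6.13) and (6.15), the continuations that stay in $D$ have total weight
$$(1+o(1))\,e^{-\lambda(\theta t-S)}\phi(x)\int\phi.$$

Let $n\in[2\delta t,\theta t]$ be an integer. Suppose the path is farther than $2\varrho$ from $Q_*$ at some time in $[n,(n+1)\wedge\theta t]$. Then either $X_n$ is farther than $\varrho$ from $Q_*$, or the path moves by $\varrho$ within unit time. Use (6.13)–(6.15) up to time $n$, and (6.1) afterwards. The relative weight of this event is at most
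$$t^C\big(e^{-c(\log t)^2}+\Gamma e^{-cr}+e^{-c\varrho^2}\big).$$
The sum over $n$ tends to zero. Since $\delta$ is arbitrary, this proves the localization in part 1, around $Z^\theta_t$ for the time horizon $\theta t$.

Next let $2\delta t\le s\le(\theta-\delta)t$, and apply (6.15) before and after time $s$. The conditional density of $X_s$ is $\phi^2$, up to an error tending to zero in $L^1$. Combine this with $\|\phi-\varphi_*\|\to0$, (5.3) and $E_r\sim E_t$. Taking $\theta=1$ completes part 1.

### 6.5 The limit laws

Under $Q_{\theta t}$, the endpoint is within a power of $\log t$ of both $Z_{\theta t}$ and $Z^\theta_t$. So these two points are w.h.p. within a power of $\log t$ of each other. The convergence in part 2 now follows from (6.9) and (6.11).

The substitution $y=\beta(z)+x$ turns the intensity $dz\,e^xdx$ into $e^{-\beta(z)}dz\,e^ydy$. This gives the joint law of $(\mathsf z_1,\mathsf m_1)$.

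For part 3, (5.1) shows that the minimizing cubes for the parameters $1$ and $\theta$ either coincide or lie at a distance of order $r$. The limit is therefore the probability that $\mathsf z_\theta=\mathsf z_1$. By the Mecke formula [LP], this probability equals
$$\iint\exp\Big\{-e^x\int e^{\max\{\beta(z)-\beta(z'),\ (\beta(z)-\beta(z'))/\theta\}}\,dz'\Big\}\,e^x\,dx\,dz.$$
Integrating in $x$ and using the homogeneity of $\beta$ gives the stated formula. ∎

## References

[BDV] L. Brasco, G. De Philippis, B. Velichkov, Faber–Krahn inequalities in sharp quantitative form, *Duke Math. J.* 164 (2015).

[BK] M. Biskup, W. König, Eigenvalue order statistics for random Schrödinger operators with doubly-exponential tails, *Comm. Math. Phys.* 341 (2016). arXiv:1311.0395.

[BKS] M. Biskup, W. König, R. S. dos Santos, Mass concentration and aging in the parabolic Anderson model with doubly-exponential tails, *Probab. Theory Related Fields* 171 (2018). arXiv:1609.00989.

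[BL] D. Boivin, T. T. H. Lê, Large deviations for Brownian motion in a random potential, *ESAIM Probab. Stat.* 24 (2020), 374–398. arXiv:1901.05660.

[DFSX] J. Ding, R. Fukushima, R. Sun, C. Xu, Distribution of the random walk conditioned on survival among quenched Bernoulli obstacles, *Ann. Probab.* 49 (2021). arXiv:1910.04449.

[DV] M. D. Donsker, S. R. S. Varadhan, Asymptotics for the Wiener sausage, *Comm. Pure Appl. Math.* 28 (1975).

[DX] J. Ding, C. Xu, Localization for random walks among random obstacles in a single Euclidean ball, *Comm. Math. Phys.* 375 (2020). arXiv:1807.08168.

[F1] R. Fukushima, Second order asymptotics for Brownian motion in a heavy tailed Poissonian potential, *Markov Process. Related Fields* 17 (2011). arXiv:1010.3875.

[F2] R. Fukushima, Annealed Brownian motion in a heavy tailed Poissonian potential, *Ann. Probab.* 41 (2013), 3462–3493.

[GMS] L. N. Grenkova, S. A. Molchanov, Yu. N. Sudarev, On the basic states of one-dimensional disordered structures, *Comm. Math. Phys.* 90 (1983).

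[LP] G. Last, M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press, 2018.

[Na] S. Nakao, On the spectral distribution of the Schrödinger operator with random potential, *Japan. J. Math.* 3 (1977).

[Pa] L. A. Pastur, The behavior of certain Wiener integrals as $t\to\infty$ and the density of states of Schrödinger equations with random potential, *Teoret. Mat. Fiz.* 32 (1977), 88–95.

[S1] A.-S. Sznitman, Fluctuations of principal eigenvalues and random scales, *Comm. Math. Phys.* 189 (1997).

[S2] A.-S. Sznitman, *Brownian Motion, Obstacles and Random Media*, Springer, 1998.

[S3] A.-S. Sznitman, On the spectral gap in the Kac–Luttinger model and Bose–Einstein condensation, *Stochastic Process. Appl.* 166 (2023). arXiv:2203.08123.
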